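# Uniqueness of Stokes waves, solitary water waves and Whitham waves, up to and including the highest wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a steady irrotational gravity wave, symmetric and monotone from crest to trough, is determined by the fluid speed at its crest once the flux and the period in the velocity potential are fixed. Equivalently, Nekrasov's equation has at most one positive solution for every value of its parameter. This holds for periodic waves on any depth and for solitary waves, and it includes the waves of extreme form. We prove the corresponding theorem for the Whitham equation. In particular, Whitham's highest wave is unique for every period and in the solitary case. The proofs rest on a virial inequality and use no computer assistance.

## 1. Introduction

Much is known about the crest of a highest wave. For water waves it is a corner of 120° [AFT, P1]. For the Whitham equation it is a cusp, whose exact asymptotics were found in [EMV] and extended to all derivatives by Lien [L]. These are local results. We address the global question of how many waves there are.

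### 1.1 Water waves

Consider a two-dimensional steady irrotational gravity wave, over a flat bed or on deep water. Assume that it is symmetric and descends from a crest to the next trough, or to infinity if it is solitary. In the moving frame, let $Q$ be the flux and $q_c$ the fluid speed at the crest. Let $g$ be gravity. For a periodic wave, let $\Gamma$ be the increase of the velocity potential over one wavelength.

A multiple $x$ of the velocity potential parametrizes half of the wave by $I=(0,p)$. The parameters are as follows.

| | $p$ | $d$ | $\beta$ | $\beta_*$ |
|---|---|---|---|---|
| periodic | $\pi$ | $2\pi Q/\Gamma\in(0,\infty]$ | $2\pi q_c^3/(3g\Gamma)$ | $\frac13\tanh d$ |
| solitary | $\infty$ | $1$ | $q_c^3/(3gQ)$ | $\frac13$ |

The angle $\theta$ between the surface and the horizontal determines the flow. It satisfies Nekrasov's equation [KN, AT1, AT2, T2]
$$
\theta=K\Big(\frac{\sin\theta}{3v}\Big),\qquad v(x)=\beta+\int_0^x\sin\theta . \tag{N}
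$$
Here $K$ is the integral operator on $I$ given by the Fourier multiplier $\tanh(d\xi)/\xi$ on odd functions, which are $2\pi$-periodic if $p=\pi$. For $d=\infty$ the multiplier is $1/|\xi|$, and Nekrasov's classical parameter is $\mu=1/\beta$.

A *solution* of (N) is a continuous integrable function $\theta:I\to(0,\pi/2]$ satisfying (N) pointwise. For extreme waves, that is $\beta=0$, we include $\theta(0+)=\pi/6$ in the definition. This is no restriction, since it is the Stokes conjecture, proved in [AFT, P1].

**Theorem 1.** *Fix $p$ and $d$ as in the table.*

1. *For every $\beta\ge0$, equation (N) has at most one solution.*
2. *There is exactly one solution $\theta_\beta$ if $0\le\beta<\beta_*$, and none otherwise.*
3. *If $p=\pi$ and $0<\beta<\beta_*$, the linearization of (N) at $\theta_\beta$ is invertible on odd periodic $C^1$ functions. The map $\beta\mapsto\theta_\beta$ is real-analytic on $(0,\beta_*)$.*

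Thus the classical global branches contain all waves of this type, and each has exactly one extreme wave.

Every nontrivial classical solitary wave whose surface is a graph is symmetric and monotone [CS, KLW]. For solitary waves we therefore obtain a complete classification.

**Corollary.** *Fix $g$ and $Q$. Up to translation, there is exactly one nontrivial classical irrotational solitary wave with graph surface for each crest speed $q_c\in(0,(gQ)^{1/3})$, and there are no others.*

### 1.2 Whitham waves

For $0<s<1$, let $k_s$ have Fourier transform $(\tanh\xi/\xi)^s$, and consider
$$w_t+(k_s*w+w^2)_x=0.$$
The Whitham equation is the case $s=\frac12$. For a travelling wave $w=\varphi(x-ct)$, the function $u=c/2-\varphi$ satisfies
$$
u^2-k_s*u=\text{constant}. \tag{W}
$$
It determines $(\varphi,c)$ up to the Galilean symmetry $(\varphi,c)\mapsto(\varphi+\gamma,c+2\gamma)$.

A *wave of period* $P\in(0,\infty]$ is a bounded, continuous, even, nonconstant solution $u\ge0$ of (W) that is nondecreasing on $(0,P/2)$ and is $P$-periodic if $P<\infty$. The constant in (W) is not prescribed. The wave is *highest* if $u(0)=0$.

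**Theorem 2.** *Let $0<s<1$, $0<P\le\infty$ and $a\ge0$. If $a=0$, assume $s\ge0.35$. Then there is at most one wave of period $P$ with $u(0)=a$.*

*For $s=\frac12$, such a wave exists if and only if $a<\frac12\widehat{k_{1/2}}(2\pi/P)$. In particular, the Whitham equation has exactly one highest wave of each period and exactly one highest solitary wave.*

For example, the $2\pi$-periodic limiting wave of [EW] must be the convex wave constructed in [EGV].

### 1.3 Earlier work

Uniqueness for Nekrasov's equation is an old problem. To my knowledge, the best previous large-amplitude results are Kobayashi's computer-assisted theorems for deep water. They give uniqueness for $\mu$ in a bounded range [K1] and for the extreme wave [K2]. I know of no global uniqueness theorem on finite depth or for solitary waves.

Both the parameter and the class of waves matter. The Froude number does not determine a solitary wave [P2], and there are periodic waves with several unequal crests per period [BDT].

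For the Whitham equation, Enciso, Gómez-Serrano and Vergara [EGV] constructed a convex, locally unique highest wave of period $2\pi$ with computer assistance. Computer-assisted work on its uniqueness is reported in [GS]. I know of no global result for other periods, for smooth waves or for solitary waves.

Besides the Stokes conjecture, we quote two results on waves.

**(E) Existence.** There is a connected set of solutions of (N), emanating from $\theta=0$ at $\beta=\beta_*$, on which $\inf\beta=0$. There is also a solution with $\beta=0$ [KN, T1, AT1, AT2]. The same holds for the Whitham equation, with $u(0)$ in place of $\beta$ and $\frac12\widehat{k_{1/2}}(2\pi/P)$ in place of $\beta_*$ [EW, TWW]. We use this only for the existence assertions.

**(C) The cusp.** If $u$ is a highest wave of (W) and $0.35\le s<1$, then $u(x)/x^s$ and $u'(x)/x^{s-1}$ have finite positive limits as $x\downarrow0$. For $s=\frac12$ this is proved analytically in [EMV]. For other $s$ it is [L, Theorem 2.1], whose proof uses interval arithmetic.

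We do not treat highest waves with $s<0.35$.

### 1.4 The method

Two waves with the same crest value give an even function $\eta$ with $\eta(0)=0$, which solves an equation containing an unknown constant. We test this equation with $(\eta/x)'$, or with $(\eta\cot\frac x2)'$ in the periodic case. The constant disappears. The dispersive term yields a coercive virial expression, and the waves themselves supply a Hardy inequality that absorbs the only term of the wrong sign.

The guiding analogy is a theorem of Frank, Lenzmann and Silvestre [FLS]: a decaying radial solution of a fractional Schrödinger equation with monotone potential is determined by its value at the origin. Our proof is different from theirs.

## 2. Ground states and invariant cones

In Sections 2 and 3, $I=(0,p)$ with $p\in\{\pi,\infty\}$. Odd and even extensions are $2\pi$-periodic when $p=\pi$. Put
$$
m(\xi)=\Big(\frac{\tanh d\xi}{\xi}\Big)^s,\qquad \ell=1/m,\qquad 0<s\le1,
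$$
where $d=\infty$ is allowed only if $p=\pi$. Let $L$ be the multiplier with symbol $\ell$. This symbol is nondecreasing in $|\xi|$, and $\ell(\xi)\le C(1+|\xi|)^s$.

By its partial fraction expansion, $\tanh(d\xi)/\xi$ is a Stieltjes function of $\xi^2$. Hence so is $m$; see [EW, §2]. Bernstein's theorem gives a positive measure $\nu$ on $(0,\infty)$ with
$$m(\xi)=\int e^{-t\xi^2}\,\nu(dt)\qquad(\xi\ne0).$$
On odd functions, the multiplier $m$ is therefore
$$K=\int S_t\,\nu(dt),$$
where $S_t$ is the Dirichlet heat semigroup on $I$. Its kernel $G(x,y)$ is symmetric and strictly positive. We use the kernel to define $KF\in[0,\infty]$ for every measurable $F\ge0$.

For $p=\pi$, let $\widetilde S_t$ be the heat semigroup with a Dirichlet condition at $0$ and a Neumann condition at $\pi$. Set
$$\widetilde K=\int e^{-3t/4}\widetilde S_t\,\nu(dt).$$
This operator also has a positive symmetric kernel, and
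$$
\widetilde K\sin\big((n+\tfrac12)x\big)=m\big(\sqrt{n^2+n+1}\big)\sin\big((n+\tfrac12)x\big),\qquad n\ge0. \tag{1}
$$

Let $\chi(x)=x$. If $p=\pi$, we also allow $\chi(x)=\sin x$. Write $\mathcal C_\chi$ for the cone of functions $F\ge0$ on $I$ such that $F/\chi$ is nonincreasing. Cones of this kind go back to the existence theory for (N) [KN, T2].

**Lemma 3.**

(a) $K\mathcal C_\chi\subset\mathcal C_\chi$.

(b) *If $p=\pi$ and $F\in\mathcal C_{\sin}$, then $\widetilde K\big(F/\cos\frac x2\big)\le (KF)/\cos\frac x2$.*

*Proof.* By monotone convergence, we may assume $F=\chi\rho$ with $\rho$ smooth, nonincreasing, constant near $0$ and zero near $p$. Then $R=(S_tF)/\chi$ is smooth up to the boundary. Write $\chi''=-\lambda\chi$ with $\lambda\in\{0,1\}$. Since $(\chi'/\chi)'=-\chi^{-2}$, the functions $R$ and $Z=R_x$ satisfy
$$
R_t=R_{xx}+2\frac{\chi'}{\chi}R_x-\lambda R,\qquad
Z_t=Z_{xx}+2\frac{\chi'}{\chi}Z_x-\Big(\frac2{\chi^2}+\lambda\Big)Z.
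$$
Initially $Z\le0$, and $Z(t,0)=0$ by parity. At the other end there are three cases.

- If $\chi=\sin x$, then $Z(t,\pi)=0$ by parity.
- If $\chi=x$ and $p=\pi$, then $Z(t,\pi)\le0$, because $R\ge0=R(t,\pi)$.
- If $p=\infty$, then $Z\to0$ as $x\to\infty$, uniformly for bounded $t$.

The equation excludes a positive interior maximum, so $Z\le0$. Integrating against $\nu$ proves (a).

For (b), take $\chi=\sin x$ and put $w=2R\sin\frac x2=(S_tF)/\cos\frac x2$. Then $w(t,0)=0$ and $w_x(t,\pi)=0$. Moreover
$$
w_t-w_{xx}+\tfrac34w=2\sin\tfrac x2\,\big(2\cot x-\cot\tfrac x2\big)R_x=-2\sin\tfrac x2\tan\tfrac x2\,Z\ge0.
$$
Hence $w\ge e^{-3t/4}\widetilde S_t(F/\cos\frac x2)$. Integrate against $\nu$. ∎

A *ground pair* $(\phi,V)$ consists of positive continuous functions on $I$ with
$$\phi=K(V\phi).$$
We call $V$ *admissible* if it belongs to a ground pair which, in the case $p=\pi$, also satisfies $V\phi\in\mathcal C_{\sin}$.

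Define
$$\phi_*(x)=\chi(x)\inf_{0<y\le x}\frac{\phi(y)}{\chi(y)}.$$
This function is continuous, and it is the largest element of $\mathcal C_\chi$ below $\phi$.

**Lemma 4.** *Let $(\phi,V)$ be a ground pair with $\int_\delta^pV\phi^2<\infty$ for all $\delta>0$. Assume that either $\int_IV\phi^2<\infty$, or $\phi(0+)$ exists in $(0,\infty)$. Suppose some $F\in\mathcal C_\chi$ satisfies*
$$V\phi_*\le F\le V\phi.$$
*Then $\phi\in\mathcal C_\chi$ and $V\phi\in\mathcal C_\chi$.*

*Proof.* The Dirichlet heat kernel has positive $x$-derivative at $x=0$. Fatou's lemma therefore gives $\liminf_{x\to0}\phi(x)/x>0$, so $\phi_*>0$.

By Lemma 3, $KF\in\mathcal C_\chi$. Also $KF\le\phi$. Therefore
$$\phi_*\ge KF\ge K(V\phi_*).$$
For $0<\lambda<1$, the function $z=\lambda\phi-\phi_*$ thus satisfies $z\le K(Vz)$.

Suppose $z$ takes both signs. Since $G>0$, we then have $z_+<K(Vz_+)$ everywhere. The integral $\int V\phi z_+$ is finite. Indeed $z_+\le\phi$, and if $\phi(0+)\in(0,\infty)$, then $\phi_*/\phi\to1$ at $0$, so that $z_+$ vanishes near $0$. Tonelli's theorem gives the contradiction
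$$
\int_I V\phi\,z_+<\int_I V\phi\,K(Vz_+)=\int_I V\phi\,z_+ .
$$

So for each $\lambda\in(0,1)$, the function $\phi_*/\phi-\lambda$ does not change sign. Since $0<\phi_*/\phi\le1$, this quotient is constant. Hence $\phi\in\mathcal C_\chi$, so $\phi_*=\phi$ and $V\phi=F$. ∎

We also record a necessary condition. Let $m_*=m(1)$ if $p=\pi$, and $m_*=m(0)$ if $p=\infty$. For a ground pair with $\phi\in L^1(I)$ and a constant $A$,
$$
V<A\text{ on }I\quad\Longrightarrow\quad m_*A>1. \tag{2}
$$
To see this, integrate $\phi=K(V\phi)$ against $e=\sin x$ or $e=1$ respectively, and use $Ke\le m_*e$.

## 3. The virial inequality

Set
$$h(x)=\cot\tfrac x2\quad(p=\pi),\qquad h(x)=1/x\quad(p=\infty).$$
Then $h>0$ and $h'<0$ on $I$, and $h(p-)=0$.

**Lemma 5.** *Let $V$ be admissible. Let $\eta\in H^1_{\rm loc}$ be even and bounded, vanish near $0$, and satisfy $\eta'\in L^2(I)$. Then*
$$
\int_I L\eta\,(h\eta)'+\frac12\int_I|h'|V\eta^2\le0. \tag{3}
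$$

*Proof.* **Reduction.** We may assume that $\eta$ is smooth, and compactly supported if $p=\infty$. For $p=\pi$ this follows by mollification. For $p=\infty$, write $L\eta=\ell(0)\eta+\Lambda\eta'$, where $\Lambda$ has a bounded symbol. Cutting off at a large scale and mollifying approximates $\eta$ boundedly and pointwise, $\eta'$ in $L^2$, and $(h\eta)'$ in $L^1\cap L^2$. In both cases the first integral converges, and Fatou's lemma handles the second.

**A Hardy inequality.** Let $A$ be $K$ or $\widetilde K$. Suppose $A(V\psi)\le\psi$ for a finite positive function $\psi$. For bounded $f$ with compact support in $I$, use
$$2f(x)f(y)\le f(x)^2\frac{\psi(y)}{\psi(x)}+f(y)^2\frac{\psi(x)}{\psi(y)}$$
to obtain $\langle Vf,A(Vf)\rangle\le\int Vf^2$. This is Schur's test.

Take $f=\Theta\mathbf 1_J$, with $\Theta$ smooth and in the form domain of $A^{-1}$, and $J\subset I$ compact. By Cauchy–Schwarz,
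$$\int Vf^2=\langle Vf,\Theta\rangle\le\Big(\int Vf^2\Big)^{1/2}\langle\Theta,A^{-1}\Theta\rangle^{1/2}.$$
Letting $J$ exhaust $I$ gives
$$
\int_IV\Theta^2\le\langle\Theta,A^{-1}\Theta\rangle. \tag{4}
$$

**The case $p=\infty$.** Put $\Theta=\eta/x$, which is odd. Then $\hat\eta=i\hat\Theta'$. Since $(\xi\ell)'\ge\ell$,
$$
\int_{\mathbb R}L\eta\,\Theta'
=\frac1{2\pi}\int\xi\ell\,\operatorname{Re}\big(\hat\Theta'\,\overline{\hat\Theta}\big)\,d\xi
=-\frac1{4\pi}\int(\xi\ell)'|\hat\Theta|^2\,d\xi
\le-\frac12\int_{\mathbb R}\Theta\,L\Theta .
$$
Apply (4) with $A=K$ and $\psi=\phi$. As $\Theta^2=|h'|\eta^2$, we obtain (3).

**The case $p=\pi$.** Expand
$$\Theta=\frac{\eta}{\sin(x/2)}=\sum_{n\ge0}b_n\sin\big((n+\tfrac12)x\big).$$
The coefficients decay rapidly, and
$$
\eta=\frac{b_0}2+\frac12\sum_{n\ge1}(b_n-b_{n-1})\cos nx,\qquad
h\eta=\frac12\sum_{n\ge1}(b_n+b_{n-1})\sin nx.
$$
Therefore
$$
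\int_IL\eta\,(h\eta)'=\frac\pi8\sum_{n\ge1}n\ell(n)(b_n^2-b_{n-1}^2)
=-\frac\pi8\sum_{n\ge0}\big[(n+1)\ell(n+1)-n\ell(n)\big]b_n^2 .
$$
The bracket is at least $\ell(n+1)$, and hence at least $\ell(\sqrt{n^2+n+1})$. By (1), the right side is at most $-\frac14\langle\Theta,\widetilde K^{-1}\Theta\rangle$.

Admissibility and Lemma 3(b) show that $\psi=\phi/\cos\frac x2$ satisfies $\widetilde K(V\psi)\le\psi$. Now (4) and the identity $\frac14\Theta^2=\frac12|h'|\eta^2$ give (3). ∎

Next we allow a singularity at the crest.

**Proposition 6.** *Let $V$ be the average of two admissible potentials. Let $\eta$ and $T$ be bounded even functions, with $\eta$ continuous, $\eta\in C^1(I)$, $\eta(0)=0$ and $\eta'\in L^2(I)$. Suppose that $L\eta-T$ is constant as a distribution, and that*
$$
\eta'(x)=o\big(x^{(s-1)/2}\big),\qquad T(x)=O\big(x^{(1-s)/2}\big)\qquad(x\downarrow0). \tag{5}
$$
*Then*
$$
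\limsup_{\varepsilon\downarrow0}\int_\varepsilon^p\Big(T\,(h\eta)'+\frac12|h'|V\eta^2\Big)\le0. \tag{6}
$$

*Proof.* Take a smooth function $\omega$ with $\omega=0$ on $[0,\frac12]$ and $\omega=1$ on $[1,\infty)$. On $I$ put $\eta_\varepsilon=\omega(x/\varepsilon)\eta$ and $\zeta_\varepsilon=\eta-\eta_\varepsilon$, and extend both evenly. By (5),
$$\|\zeta_\varepsilon\|_2=o(\varepsilon^{1+s/2}),\qquad\|\zeta_\varepsilon'\|_2=o(\varepsilon^{s/2}).$$
Interpolation gives
$$\|L\zeta_\varepsilon\|_2\le C\|\zeta_\varepsilon\|_{H^s}=o(\varepsilon^{1-s/2}).$$
Also $(h\eta_\varepsilon)'=o(x^{(s-3)/2})$ as $x\downarrow0$, uniformly in $\varepsilon$, and this function vanishes for $x<\varepsilon/2$. Consequently
$$
\|(h\eta_\varepsilon)'\|_2=O(\varepsilon^{s/2-1}),\qquad\int_0^\varepsilon|T(h\eta_\varepsilon)'|=o(1).
$$
Since $\int_I(h\eta_\varepsilon)'=0$, the constant $L\eta-T$ contributes nothing, and
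$$\int_IL\eta_\varepsilon\,(h\eta_\varepsilon)'=\int_\varepsilon^pT\,(h\eta)'+o(1).$$
Apply Lemma 5 to $\eta_\varepsilon$ with each of the two potentials, and average. ∎

We will bound the integral in (6) from below by means of an identity. If $f'=\kappa\eta'$ and $B\in C^1(I)$, then
$$
B\kappa f\,(h\eta)'+\tfrac12|h'|B\kappa^2\eta^2
=\tfrac12(Bhf^2)'-\tfrac12B'hf^2+\tfrac12|h'|B(f-\kappa\eta)^2. \tag{7}
$$
This follows by expanding both sides and using $h'=-|h'|$.

## 4. Proof of Theorem 2

If $P<\infty$, put $d=2\pi/P$ and replace $u$ by $d^su(\cdot/d)$. If $P=\infty$, put $d=1$. We are then in the setting of Section 2, and $u^2-k*u$ is constant, where $\hat k=m$.

We recall some standard facts, whose proofs in [EW, §§2, 5] apply to every $s\in(0,1)$. The kernel $k$ is completely monotone on $(0,\infty)$, and it decays exponentially with all its derivatives. It is a positive multiple of $|x|^{s-1}$ plus a real-analytic function, so it satisfies the hypotheses of [L]. Convolution with $k$ gains $s$ derivatives, so $u$ is smooth wherever $u>0$.

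**Each wave gives an admissible potential.** On $I$, the derivative of $u^2$ is $K$ applied to the nonzero positive measure $du$. Hence $u$ is strictly increasing, and so it is positive and smooth on $I$. Thus
$$\phi=(u^2)'=K(u')>0,\qquad V=\frac1{2u}$$
form a ground pair.

If $a=0$, then (C) gives $V\phi^2=O(x^{3s-2})$ and $\phi^2=O(x^{4s-2})$. Both are integrable at $0$ because $s>\frac13$. If $a>0$, both are bounded near $0$.

For $p=\pi$, apply Lemma 4 with $\chi=\sin x$ and $F=V\phi_*$. This $F$ belongs to $\mathcal C_{\sin}$ because $V$ decreases. Hence $V$ is admissible.

For $p=\infty$, admissibility is automatic, but we need $\phi\in L^2(I)$. Since $G(x,y)\le k(x-y)$,
$$0<u'(x)\le Ck(x-1)+C\big(k*(u'\mathbf 1_{(1,\infty)})\big)(x)\qquad(x\ge2).$$
Here $u'\in L^1(I)$, and $k\in L^1\cap L^q$ for some $q>1$. Finitely many applications of Young's inequality give $u'\in L^2(1,\infty)$. Hence $\phi\in L^2(I)$.

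**Uniqueness.** Let $u_0,u_1$ be waves with the same period and the same value at $0$. Put
$$
\eta=u_1^2-u_0^2,\qquad T=u_1-u_0,\qquad B=\frac1{u_0+u_1},\qquad V=\frac1{4u_0}+\frac1{4u_1}.
$$
Then $L\eta-T$ is constant, $T=B\eta$, $B\le V$ and $B'<0$ on $I$.

If $a>0$, then (5) holds by smoothness. If $a=0$, then $\eta'=O(x^{2s-1})$ and $T=O(x^s)$, which imply (5) because $s>\frac13$. In both cases $Bh\eta^2\to0$ at $0$; for $a=0$ it is $O(x^{3s-1})$.

Use (7) with $\kappa=1$ and $f=\eta$. Integrate over $(\varepsilon,b)$, discard the nonnegative boundary term at $b$, and let $b\uparrow p$. This gives
$$
\int_\varepsilon^p\Big(T(h\eta)'+\frac12|h'|V\eta^2\Big)\ge\frac12\int_\varepsilon^p|B'|h\eta^2-o(1).
$$
By Proposition 6, $\eta\equiv0$. Hence $u_0=u_1$.

**Existence.** For $a>0$, each wave satisfies $1/(2u)<1/(2u(0))$ on $I$. After undoing the scaling, (2) gives $a<\frac12\widehat{k_s}(2\pi/P)$. For $s=\frac12$, every $a\ge0$ below this bound occurs, by (E) and connectedness. ∎

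## 5. A priori estimates for water waves

From now on $s=1$. Let $\theta$ be any solution of (N). Extend $\theta$ oddly and $v$ evenly. Then
$$\phi=\theta,\qquad V=\frac{\sin\theta}{3v\theta}$$
form a ground pair. The integrability hypotheses of Lemma 4 hold: we use the first alternative if $\beta>0$ and the second if $\beta=0$.

Test (N) against $L\psi$, where $\psi$ is an odd test function, and integrate by parts. This gives
$$
L\theta=\tfrac13(\log v)' \tag{8}
$$
as distributions. There is no boundary term at $0$, since $v\sim x/2$ when $\beta=0$.

Extend $\theta$ to a bounded harmonic function in $-d<y<0$, vanishing on the bed (or as $y\to-\infty$). Let $\tau$ be the Poisson extension of $\frac13\log(3v)$, with a Neumann condition on the bed. Equation (8) says that $\tau+i\theta$ is holomorphic:
$$\tau_x=\theta_y,\qquad\tau_y=-\theta_x.$$
Since $v'=\sin\theta$, Schauder estimates show that $\tau$ and $\theta$ are smooth up to $y=0$ wherever $v>0$. In particular, $\theta(0)=0$ when $\beta>0$.

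The first estimate is the classical fact that the pressure increases into the fluid; compare [T2]. We include a proof that covers all our cases.

**Lemma 7.** *On $I$, $3v\theta'\le\cos\theta$.*

*Proof.* Let $Y$ be the imaginary part of a primitive of $e^{-\tau-i\theta}$, so that
$$Y_x=-e^{-\tau}\sin\theta,\qquad Y_y=e^{-\tau}\cos\theta\ge0.$$
The function $\Pi=\frac12e^{2\tau}+Y$ is subharmonic and even in $x$, and it is periodic if $p=\pi$. On the surface, $\tau_x=e^{-3\tau}\sin\theta$, so $\Pi_x=0$ there. Normalize $Y$ so that $\Pi=0$ on the surface away from the crests.

Then $Y\le0$, and $\tau$ is bounded above, so $\Pi$ is bounded above. If $d<\infty$, then $\Pi_y=e^{-\tau}>0$ on the bed, so the even reflection of $\Pi$ across the bed is subharmonic.

The Phragmén–Lindelöf principle in a strip or half-plane allows a discrete exceptional set on the boundary. It gives $\Pi\le0$. Thus, on $I\times\{0\}$,
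$$0\le\Pi_y=-e^{2\tau}\theta'+e^{-\tau}\cos\theta.$$
Since $e^{3\tau}=3v$ there, the lemma follows. ∎

**Lemma 8.** *Let $M=\sup\theta$ and $\bar v=\sup v$. Then:*

(a) *$\theta(x)/x$ is nonincreasing;*

(b) *$M\le\pi/3$, and $M\bar v<3$ if $p=\pi$;*

(c) *$(\beta+x)\,\theta'\le\cos\theta$ on $I$;*

(d) *$V$ is admissible.*

The bound $M\le\pi/3$ is known [T2]. The point of (c) is that, unlike Lemma 7, it is preserved under convex combinations of $\theta$.

*Proof.* (a) Apply Lemma 4 with $\chi=x$ and $F=\sin\theta_*/(3v)$. Since $0<\theta_*\le\theta\le\pi/2$, monotonicity and concavity of the sine give
$$
V\theta_*\le\frac{\sin\theta_*}{3v}\le V\theta. \tag{9}
$$
For $x<y$ they also give
$$\sin\theta_*(x)\ge\sin\big(\tfrac xy\theta_*(y)\big)\ge\tfrac xy\sin\theta_*(y).$$
As $v$ increases, $F\in\mathcal C_x$. This proves (a).

Consequently $\theta(y)\ge y\theta(x)/x$ for $y<x$. Integration yields
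$$
v(x)-\beta\ge x\,\frac{1-\cos\theta(x)}{\theta(x)}\ge\frac x2\sin\theta(x). \tag{10}
$$

(b) For $d<\infty$, the convolution kernel on the line is $k(x)=\frac1\pi\log\coth\frac{\pi|x|}{4d}$. For $x>0$ it satisfies
$$-k'(x)=\frac1{2d\sinh(\pi x/2d)}\le\frac1{\pi x}.$$
The Dirichlet heat kernel of $I$ is at most that of $(0,\infty)$. Hence, also in the limiting case $d=\infty$,
$$
G(x,y)\le\frac1\pi\log\frac{x+y}{|x-y|},\qquad\text{and so}\qquad\int_IG(x,y)\frac{dy}y\le\frac\pi2.
$$
By (10),
$$\frac{\sin\theta}{3v}\le\frac2{3x}\Big(1-\frac\beta{\bar v}\Big).$$
Equation (N) now gives $M\le\frac\pi3(1-\beta/\bar v)$. If $p=\pi$, it follows that
$$M\bar v\le\frac\pi3(\bar v-\beta)\le\frac{\pi^2}3\sin\frac\pi3=\frac{\pi^2}{2\sqrt3}<3.$$

(c) We may assume $\theta'(x)>0$. Put $\sigma=(1-\cos\theta)/\theta$. This is an increasing function of $\theta\in(0,\pi/2]$, and $\sigma<1$. By (10), $v\ge\beta+\sigma x$. We use the fact that $\cos\frac34<\frac34$.

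If $\theta(x)\ge\frac34$, then $\sigma>\frac13$. So $\beta+x\le3v$, and Lemma 7 applies.

If $\theta(x)<\frac34$, use Lemma 7 and the inequality $x\theta'\le\theta$ from (a):
$$
(\beta+x)\theta'\le v\theta'+(1-\sigma)x\theta'\le\cos\theta+\big(\theta+\tfrac13\cos\theta-1\big).
$$
The last bracket increases with $\theta$ and is negative at $\theta=\frac34$.

(d) Only $p=\pi$ needs proof. Let $\vartheta$ be the minorant $\theta_*$ for $\chi=\sin x$, and put $F=\sin\vartheta/(3v)$. Inequality (9) still holds. By Lemma 4, it suffices to show that $F\in\mathcal C_{\sin}$.

The function $\vartheta$ is positive and locally Lipschitz, and $\vartheta'\le\vartheta\cot x$ almost everywhere. Therefore
$$
\Big(\log\frac F{\sin x}\Big)'\le-(1-\vartheta\cot\vartheta)\cot x-\frac{\sin\vartheta}{\bar v}. \tag{11}
$$
The right side is negative for $x\le\pi/2$.

For $x>\pi/2$ we have $\vartheta\le\theta(\frac\pi2)\sin x\le M\sin x$. Since $2M^2<3$,
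$$
|\cos x|\le1-\tfrac12\sin^2x\le1-\tfrac13\vartheta^2\le\frac{\sin^2\vartheta}{\vartheta^2}.
$$
Using $\sin\vartheta-\vartheta\cos\vartheta\le\vartheta^3/3$ and then (b), we obtain
$$
(1-\vartheta\cot\vartheta)|\cot x|\le\frac{\vartheta^3|\cos x|}{3\sin\vartheta\,\sin x}\le\frac M3\sin\vartheta<\frac{\sin\vartheta}{\bar v}.
$$
So the right side of (11) is negative on all of $I$. ∎

## 6. Proof of Theorem 1

### Uniqueness

Let $\theta_0,\theta_1$ solve (N) with the same $\beta$. Let $v_j$ and $V_j$ be the associated functions from Section 5. Put
$$
\eta(x)=\int_0^x(\theta_1-\theta_0),\qquad T=\frac13\log\frac{v_1}{v_0},\qquad V=\frac{V_0+V_1}2.
$$
By (8), $L\eta-T$ is constant. The functions $\eta$ and $T$ are bounded, and $\eta'\in L^2(I)$. Moreover $\eta'(0+)=0$, since both angles tend to $0$ if $\beta>0$ and to $\pi/6$ if $\beta=0$. By Lemma 8(d), Proposition 6 applies, so (6) holds.

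For $0\le r\le1$ define
$$
\theta_r=(1-r)\theta_0+r\theta_1,\qquad v_r=\beta+\int_0^x\sin\theta_r,
$$
$$
\kappa_r=\cos\theta_r,\qquad f_r=\partial_rv_r,\qquad B_r=\frac1{3v_r\kappa_r}.
$$
Here $\kappa_r\ge\frac12$ by Lemma 8(b). We have $f_r(0)=0$, $f_r'=\kappa_r\eta'$, and
$$
T=\int_0^1\frac{f_r}{3v_r}\,dr=\int_0^1B_r\kappa_rf_r\,dr. \tag{12}
$$

**Step 1: $B_r'<0$.** By Lemma 8(c) and concavity of the cosine,
$$(\beta+x)\theta_r'\le(1-r)\cos\theta_0+r\cos\theta_1\le\cos\theta_r.$$
Since $0<v_r<\beta+x$, it follows that
$$(v_r\cos\theta_r)'=\sin\theta_r\,(\cos\theta_r-v_r\theta_r')>0.$$

**Step 2: $\int_0^1B_r\kappa_r^2\,dr\le V$.** Concavity of the sine gives $v_r\ge(1-r)v_0+rv_1$. Hence
$$\frac1{v_r}\le\frac{1-r}{v_0}+\frac r{v_1}.$$
Next, $\theta_r\ge r\theta_1$, and $\cos(r\theta_1)$ decreases in $r$. By Chebyshev's integral inequality,
$$
\int_0^1r\cos\theta_r\,dr\le\int_0^1r\cos(r\theta_1)\,dr\le\frac12\int_0^1\cos(r\theta_1)\,dr=\frac{\sin\theta_1}{2\theta_1}.
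$$
Symmetrically, $\int_0^1(1-r)\cos\theta_r\,dr\le\sin\theta_0/(2\theta_0)$. Therefore
$$\int_0^1B_r\kappa_r^2\,dr=\int_0^1\frac{\cos\theta_r}{3v_r}\,dr\le\frac{V_0+V_1}2.$$

**Step 3: conclusion.** Apply (7) to $(B_r,\kappa_r,f_r)$, and integrate over $r\in(0,1)$ and $x\in(\varepsilon,b)$. Discard the last term of (7) and the boundary term at $b$, both of which are nonnegative. Let $b\uparrow p$. By (12) and Steps 1 and 2,
$$
\int_\varepsilon^p\Big(T(h\eta)'+\frac12|h'|V\eta^2\Big)
\ge\frac12\int_0^1\!\!\int_\varepsilon^p|B_r'|\,hf_r^2\,dx\,dr-\frac12\int_0^1(B_rhf_r^2)(\varepsilon)\,dr.
$$
Uniformly in $r$, we have $f_r(\varepsilon)=o(\varepsilon)$ and $B_r(\varepsilon)h(\varepsilon)=O(\varepsilon^{-2})$. So the last term tends to zero, and (6) forces
$$\int_0^1\!\!\int_I|B_r'|\,hf_r^2\,dx\,dr=0.$$
By Step 1, $f_r\equiv0$ for almost every $r$. Since $f_r'=\kappa_r(\theta_1-\theta_0)$, we conclude that $\theta_0=\theta_1$. This proves part 1.

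### The range of $\beta$

If $\beta>0$, the potential of any solution satisfies $V<1/(3\beta)$. So (2) gives $\beta<m_*/3=\beta_*$. Conversely, (E) and connectedness give a solution for every $\beta\in[0,\beta_*)$. This proves part 2.

### Nondegeneracy

Let $p=\pi$ and $0<\beta<\beta_*$, and let $\theta$ be the solution. Let $X$ be the space of odd $2\pi$-periodic $C^1$ functions. The map
$$(\beta,\theta)\mapsto\theta-K\Big(\frac{\sin\theta}{3v}\Big)$$
is real-analytic from a neighbourhood of this solution in $\mathbb R\times X$ into $X$. Since $K$ maps $X$ boundedly into $H^2$, the derivative in $\theta$ is the identity minus a compact operator.

Let $\dot\theta$ lie in its kernel, and put
$$
\eta=\int_0^x\dot\theta,\qquad\kappa=\cos\theta,\qquad f=\int_0^x\kappa\dot\theta,\qquad B=\frac1{3v\kappa},\qquad T=\frac f{3v}=B\kappa f.
$$
The linearized equation is $L\dot\theta=T'$, so $L\eta-T$ is constant. Lemma 7 gives $B'<0$, and
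$$B\kappa^2=\frac{\cos\theta}{3v}\le\frac{\sin\theta}{3v\theta}=V.$$
Proposition 6 and (7) give $f\equiv0$, exactly as in Step 3. Hence $\dot\theta=0$, and the linearization is invertible.

The analytic implicit function theorem now gives a local analytic curve of zeros parametrized by $\beta$. The Fatou argument in Lemma 4, applied at both endpoints, gives $\theta'(0)>0>\theta'(\pi)$. Also $\theta\le\pi/3$. Nearby zeros therefore take values in $(0,\pi/2)$ on $I$, and by part 1 they are the solutions $\theta_\beta$. This proves part 3. ∎
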